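\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{lmodern,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Polynomial stability of the Brunn--Minkowski inequality]
{A transport proof of polynomial stability for the Brunn--Minkowski and Pr\'ekopa--Leindler inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Brunn--Minkowski inequality is stable, for arbitrary measurable sets, with a polynomial dependence on the dimension. If $A,B\subset\R^n$ have volume $1$ and $|(A+B)/2|\leq 1+\ep$, then both sets are within $Cn\ep^c$, in symmetric difference, of translates of one convex set, where $C,c>0$ are universal. The same holds for the Pr\'ekopa--Leindler inequality and arbitrary measurable functions. The proof combines the Knothe map with a partial transport problem whose cost is the remainder in the above tangent inequality.
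\end{abstract}

\section{Introduction}

Let $t\in(0,1)$. A triple $(f,g,h)$ of nonnegative integrable functions on $\R^n$ will be called \emph{admissible} if
\begin{equation}\label{adm}
h((1-t)x+ty)\geq f(x)^{1-t}g(y)^t,\qquad \forall x,y\in\R^n.
\end{equation}
The Pr\'ekopa--Leindler inequality states that $\int h\geq(\int f)^{1-t}(\int g)^t$ for such a triple. When $f$ and $g$ are probability densities, equality forces the three functions to be translates of one log-concave density. For indicator functions one obtains the Brunn--Minkowski inequality, and the extremal sets are convex. We ask how small the deficit must be, \emph{in terms of the dimension}, for these conclusions to hold approximately.

\smallskip
Our main result is that a polynomially small deficit is enough. No convexity or regularity is assumed.

\begin{thm}\label{main}
For every $\tau\in(0,1/2]$ there are $C,c>0$, depending only on $\tau$, with the following property. Let $n\geq1$, $t\in[\tau,1-\tau]$ and $\ep\in(0,1]$. If $(f,g,h)$ is an admissible triple on $\R^n$ with $\int f=\int g=1$ and $\int h\leq1+\ep$, then there are a log-concave probability density $F$ and $a,b\in\R^n$ such that
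\[
\|f(\cdot+a)-F\|_1+\|g(\cdot+b)-F\|_1+\|h(\cdot+(1-t)a+tb)-F\|_1\leq Cn\,\ep^{c}.
\]
\end{thm}

Below, $|\cdot|$ denotes the outer Lebesgue measure of a set, as well as the Euclidean norm of a vector.

\begin{cor}\label{cor:sets}
For every $\tau\in(0,1/2]$ there are $C,c>0$, depending only on $\tau$, such that the following holds for $t\in[\tau,1-\tau]$ and $\ep\in(0,1]$. If $A,B\subset\R^n$ are measurable, $|A|=|B|=1$ and $|(1-t)A+tB|\leq1+\ep$, then there are a convex set $K$ and $a,b\in\R^n$ with
\[
|A\triangle(K+a)|+|B\triangle(K+b)|\leq Cn\,\ep^c.
\]
\end{cor}

\begin{rem}
These bounds become informative as soon as $\ep$ is below a fixed negative power of $n$. Such a restriction is necessary, already for boxes (Remark \ref{rem:examples}). Our exponent $c$ is small and certainly not optimal. We do not obtain the sharp exponent $1/2$ together with a polynomial constant.
\end{rem}

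For \emph{convex} sets, stability with a polynomial constant and the exponent $1/2$ was proved by Figalli, Maggi and Pratelli \cite{FMP09,FMP10}. The power of $n$ was then lowered by Segal \cite{Seg12}, Harutyunyan \cite{Har18}, and Kolesnikov and Milman \cite{KM22}. Eldan and Klartag \cite{EK14} studied the high-dimensional regime for convex bodies, in Wasserstein distance. The case where one of the two sets is convex is treated in \cite{CM17,BJ17}.

For arbitrary sets one must also produce the convex set $K$, and the problem is of a different nature. Christ \cite{Chr12} obtained a qualitative statement, and Figalli and Jerison \cite{FJ17} a power estimate whose exponent deteriorates rapidly with $n$. Van Hintum, Spink and Tiba \cite{vHST22} found the sharp exponent when $A=B$, and Figalli, van Hintum and Tiba \cite{FvHT23} found it in general. For arbitrary functions, the first power estimate is due to B\"or\"oczky, Figalli and Ramos \cite{BFR24}, and the sharp exponent to Figalli, van Hintum and Tiba \cite{FvHT25}. These are the closest results to ours, and they are stronger when $n$ is fixed and $\ep\to0$. However, they do not give a polynomial dependence on $n$. For estimates that compare a set with its convex hull, an exponential dependence is in fact unavoidable (Remark \ref{rem:examples}). To our knowledge, it was open whether a deficit $n^{-C}$ implies any closeness to a convex set, even when $A=B$.

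\smallskip
Corollary \ref{cor:sets} can be put in the form used in \cite{FMP09}. For measurable sets of positive finite measure, put $A_0=|A|^{-1/n}A$, $B_0=|B|^{-1/n}B$, and let $\mathcal{A}(A,B)$ be the infimum of $|A_0\triangle(K+a)|+|B_0\triangle(K+b)|$ over convex sets $K$ and $a,b\in\R^n$.

\begin{cor}\label{cor:FMP}
If $\tau\leq |B|^{1/n}/(|A|^{1/n}+|B|^{1/n})\leq1-\tau$, then
\[
|A+B|^{1/n}\geq\big(|A|^{1/n}+|B|^{1/n}\big)\left(1+\Big(\frac{\mathcal{A}(A,B)}{Cn^2}\Big)^{C}\right),
\]
where $C$ depends only on $\tau$.
\end{cor}

The starting point of the proof is an idea of Cordero-Erausquin and Gozlan \cite{CEG17}. Along the Knothe map, they read the remainder in a transport proof on one-dimensional conditional laws, where dimension-free estimates are available. The price is that each conditional law is controlled only after being recentered. We treat the Pr\'ekopa--Leindler deficit in this way, and find that the restrictions of $f$ to lines in a fixed direction are, on average, nearly log-concave (Proposition \ref{prop:fibres}). This property is insensitive to recentering. It allows us to remove a Gaussian regularization one coordinate at a time, with errors that add up instead of being multiplied.

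The regularized density is handled by the following result, which is the main new step. We write $\B_r$ for the closed centered ball of radius $r$, and $\gamma_\sigma$ for the centered Gaussian density with covariance $\sigma^2\,\mathrm{Id}$.

\begin{thm}\label{thm:smooth}
Let $\tau\leq t\leq1/2$ and $N\geq\max(n,N_0)$, where $N_0$ depends only on $\tau$. Let $(u,u,H)$ be an admissible triple on $\R^n$ such that $u$ vanishes outside $\B_N$ and
\[
\frac12\leq\int u\leq1,\qquad \int(H-u)\leq N^{-61/\tau}.
\]
Then there is a log-concave function $F$ with $\|u*\gamma_1-F\|_1\leq 11/N$.
\end{thm}

It is easy to see that $-\log(u*\gamma_1)$ has an almost nonnegative Hessian outside a set of small mass. The difficulty is to pass from this to a global statement. In high dimension, segments between typical points run through atypical ones, about which the hypothesis says nothing. We get around this by matching the pairs of points that violate the above tangent inequality, using the violation itself as a transport cost. The segments of an optimal matching cannot concentrate on a small set.

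\medskip
Section 2 collects the facts on admissible triples and log-concave densities that we need. Section 3 is about the Knothe map. Theorem \ref{thm:smooth} is proved in Section 4 and Theorem \ref{main} in Section 5. Section 6 contains the statements on sets.

\section{Some observations about admissible triples and log-concave densities}

Exchanging $f$ and $g$ if necessary, we assume from now on that $\tau\leq t\leq1/2$. All functions are Borel: one can decrease $f,g$ and increase $h$ on null sets to achieve this. We write $\varphi(S)=\int_S\varphi$.

Admissibility is preserved by a common linear change of variables, and by translating $f$, $g$, $h$ by $a$, $b$, $(1-t)a+tb$. By the Pr\'ekopa--Leindler inequality, it is also preserved by taking marginals, and by convolving the three functions with a Gaussian in some or all of the coordinates. Wherever we use this, the resulting functions are finite everywhere. Taking $x=y$ in \eqref{adm} gives $h\geq\min(f,g)$. Hence, if $\int h\leq1+\ep$ and $F$ is a probability density,
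\begin{equation}\label{hclose}
\|h-F\|_1=2\int(F-h)_++\int(h-F)\leq2\|f-F\|_1+2\|g-F\|_1+\ep.
\end{equation}

We use the case $n=1$ of the main theorem of \cite{BFR24}, in the following form.

\begin{thm}[\cite{BFR24}]\label{thm:1d}
There are $C_0\geq4$ and $c_0\in(0,1]$, depending only on $\tau$, such that for every $\ep>0$ and every admissible triple on $\R$ with $\int f=\int g=1$ and $\int h\leq1+\ep$, there are a log-concave probability density $\ell$ and $a,b\in\R$ with
\[
\|f(\cdot+a)-\ell\|_1+\|g(\cdot+b)-\ell\|_1\leq C_0\ep^{c_0}.
\]
\end{thm}

Recall from \cite[Section 5]{LV07} that if $\xi$ has a log-concave density $\ell$ on $\R$ and standard deviation $s$, then
\begin{equation}\label{1dfacts}
\|\ell\|_\infty\leq1/s\qquad\text{and}\qquad\P(|\xi-\E\xi|>rs)\leq e^{1-r},\quad\forall r>0.
\end{equation}
The level sets of an integrable log-concave function $\ell$ on $\R$ are intervals, so
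\begin{equation}\label{shift}
\|\ell(\cdot+a)-\ell\|_1=2\int_0^\infty\min\big(|a|,|\{\ell>r\}|\big)\,dr.
\end{equation}
In particular $\|\ell(\cdot+a)-\ell\|_1/|a|$ increases to $2\|\ell\|_\infty$ as $|a|\downarrow0$.

We also need the isoperimetric inequality of Lov\'asz and Simonovits \cite{LS93}. If $F$ is log-concave on a convex body of diameter $D$, partitioned into measurable sets $S_1,S_2,S_3$ with $\mathrm{dist}(S_1,S_2)\geq r$, then
\begin{equation}\label{LS}
F(S_3)\geq\frac rD\min\big(F(S_1),F(S_2)\big).
\end{equation}

The next lemma is a crude form of a standard bound on the perimeter of a log-concave density.

\begin{lem}\label{lem:perimeter}
Let $F$ be a log-concave probability density on $\R^n$ such that every slab of mass at least $9/10$ has width at least $w$. Writing $x=(x',s)$, where $s$ is any one of the coordinates, we have
\[
\int\|F(x',\cdot)\|_\infty\,dx'\leq42n^2/w.
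\]
\end{lem}

\proof
Let $M=\sup F$ and $L=\{F\geq e^{-20n}M\}$. Integrating $\sqrt{F(x)F(x_0)}\leq F(\frac{x+x_0}2)$ in $x$ gives $\int\sqrt{MF}\leq2^n$. So $F(L^c)\leq e^{-10n}2^n\leq1/10$, and the convex set $L$ has width at least $w$ in every direction. By John's theorem it contains an open ball of radius $r=w/(2n)$, which we may take centered at $0$. If $|a|<\eta r$ with $\eta<1$, then
\[
F((1-\eta)y+a)\geq F(y)^{1-\eta}F(a/\eta)^\eta\geq e^{-20n\eta}F(y),\qquad\forall y\in\R^n.
\]
Thus $F(\cdot+a)$ and $F$ are both bounded below by $e^{-20n\eta}F(\cdot/(1-\eta))$, whose integral is at least $1-21n\eta$. Hence $\|F(\cdot+a)-F\|_1\leq42n|a|/r$. Let $a\to0$ along the chosen axis and use \eqref{shift} on each line.
\endproof

For a nonnegative $\varphi\in L^1(\R)$, let $d(\varphi)$ be its distance in $L^1$ to the integrable log-concave functions, including $0$. This quantity is homogeneous, $1$-Lipschitz and translation invariant. The following lemma says that convolution cannot bring a nearly log-concave function much closer to a flat one.

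\begin{lem}\label{lem:unsmooth}
Let $\varphi,\psi\in L^1(\R)$ be nonnegative, $\sigma>0$ and $\eta\in(0,1)$. Then
\[
\|\varphi-\psi\|_1\leq\|\varphi*\gamma_\sigma-\psi\|_1+2d(\varphi)+4\eta\int\varphi+6\sigma\eta^{-3/2}\|\psi\|_\infty.
\]
\end{lem}

\proof
Let $\ell$ be log-concave with mass $M>0$, and let $s$ be the standard deviation of $\ell/M$. We claim that
\begin{equation}\label{claim}
\|\ell-\psi\|_1\leq\|\ell*\gamma_\sigma-\psi\|_1+2\eta M+6\sigma\eta^{-3/2}\|\psi\|_\infty.
\end{equation}
If $s\geq\sigma/\eta$, then \eqref{1dfacts} and \eqref{shift} give $\|\ell*\gamma_\sigma-\ell\|_1\leq2\eta M$, which is enough. Otherwise $\ell*\gamma_\sigma/M$ has variance at most $2\sigma^2/\eta^2$. By Chebyshev's inequality, $\ell*\gamma_\sigma$ has mass at most $\eta M$ outside an interval of length $3\sigma\eta^{-3/2}$. Therefore
\[
\int\min(\ell*\gamma_\sigma,\psi)\leq\eta M+3\sigma\eta^{-3/2}\|\psi\|_\infty.
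\]
Since $\|\ell*\gamma_\sigma-\psi\|_1=M+\int\psi-2\int\min(\ell*\gamma_\sigma,\psi)$ and $\|\ell-\psi\|_1\leq M+\int\psi$, we get \eqref{claim} again. The claim is trivial for $\ell=0$.

Now choose $\ell$ with $\|\varphi-\ell\|_1$ arbitrarily close to $d(\varphi)$ and at most $\int\varphi$. Then $M\leq2\int\varphi$, and the lemma follows because convolution is a contraction of $L^1$.
\endproof

\section{Some background on mass transport}

The following lemma is the pointwise estimate behind Knothe's proof of the Brunn--Minkowski inequality \cite{Kno57}. See \cite{McC97} for its analogue for the Brenier map. We include the argument because our densities have no regularity.

\begin{lem}\label{lem:knothe}
Let $f,g$ be probability densities on $\R^k$, and let $(X,Y)$ be their Knothe coupling. Then $Z=(1-t)X+tY$ has a density $m$, and
\[
m(Z)\leq f(X)^{1-t}g(Y)^t\qquad\text{almost surely}.
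\]
In particular, if $(f,g,h)$ is admissible then $m\leq h$ almost everywhere.
\end{lem}

\proof
When $k=1$, we have $X=Q_f(U)$ and $Y=Q_g(U)$, where $U$ is uniform on $(0,1)$ and $Q_f,Q_g$ are the quantile functions. These are strictly increasing, and $Q=(1-t)Q_f+tQ_g$ is the quantile function of $Z$. Since $X$ is a Lipschitz function of $Z$, the law of $Z$ charges no null set, so it has a density $m$. Differentiating the identity $\int_{-\infty}^{Q_f(u)}f=u$ gives $Q_f'(u)=1/f(Q_f(u))$ for almost every $u$, and similarly for $g$ and $m$. Hence
\[
\frac1{m(Z)}=\frac{1-t}{f(X)}+\frac t{g(Y)}\geq\frac1{f(X)^{1-t}g(Y)^t}.
\]

In general, take independent uniform variables $U_1,\ldots,U_k$. Define $X_i$ as the quantile of order $U_i$ of the conditional law, under $f$, of the $i$-th coordinate given $X_1,\ldots,X_{i-1}$. Define $Y_i$ in the same way from $g$. By strict monotonicity, $(Z_1,\ldots,Z_{i-1})$ determines $(U_1,\ldots,U_{i-1})$. So the one-dimensional inequality applies to the conditional densities of $X_i$, $Y_i$ and $Z_i$. It remains to multiply these $k$ inequalities.
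\endproof

We now read the deficit on the last conditional laws of this coupling, in the spirit of \cite{CEG17}.

\begin{prop}\label{prop:fibres}
Let $(f,g,h)$ be admissible on $\R^n$, with $\int f=\int g=1$ and $\int h\leq1+\ep$. Write $x=(x',s)$, where $s$ is any one of the coordinates. Then
\[
\int d\big(f(x',\cdot)\big)\,dx'\leq C_0\ep^{c_0},
\]
and the same holds for $g$.
\end{prop}

\proof
For $n=1$ this is Theorem \ref{thm:1d}. Otherwise, let $f',g',h'$ be the marginals in the variable $x'$, and let $X',Y',Z',m$ be given by Lemma \ref{lem:knothe} for $f',g'$. Almost surely,
\[
\frac{f(X',\cdot)}{f'(X')},\qquad\frac{g(Y',\cdot)}{g'(Y')},\qquad\frac{h(Z',\cdot)}{f'(X')^{1-t}g'(Y')^t}
\]
form an admissible triple on $\R$, whose first two members are probability densities. Write $1+\Xi$ for the integral of the third one. Then $\Xi\geq0$ by the Pr\'ekopa--Leindler inequality, and
\[
1+\E\,\Xi\leq\E\left[\frac{h'(Z')}{m(Z')}\right]\leq\int h'\leq1+\ep.
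\]
By Theorem \ref{thm:1d} and Jensen's inequality,
\[
\int d\big(f(x',\cdot)\big)\,dx'=\E\left[d\Big(\frac{f(X',\cdot)}{f'(X')}\Big)\right]\leq C_0\E[\Xi^{c_0}]\leq C_0\ep^{c_0}.
\]
The argument for $g$ is identical.
\endproof

In the next section we use two standard facts about optimal plans for a continuous cost on a compact set \cite[Chapter 5]{Vil09}. Their support is cyclically monotone, and there are continuous Kantorovich potentials.

We also use the area formula \cite[3.1.8 and 3.2.5]{Fed69} for a map $P$ which is approximately differentiable almost everywhere on a Borel set $\mathcal{Y}$. After a null set is removed from $\mathcal Y$, the set $\{\det DP=0\}$ has a null image. If $\det DP\neq0$ on $\mathcal Y$, the image under $P$ of a density $\alpha$ on $\mathcal Y$ has density
\begin{equation}\label{area}
z\longmapsto\sum_{y\in\mathcal Y,\ P(y)=z}\frac{\alpha(y)}{|\det DP(y)|}.
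\end{equation}

\section{A local-to-global principle for the above tangent inequality}

For a smooth function $W$ on $\R^n$, let
\[
\D_W(x,y)=W(x)-W(y)-\nabla W(y)\cdot(x-y)
\]
be the height of its graph at $x$ above the tangent plane at $y$. Note that
\begin{equation}\label{sym}
\D_W(x,y)+\D_W(y,x)=(\nabla W(x)-\nabla W(y))\cdot(x-y).
\end{equation}
We shall measure the failure of convexity on a set by a lower bound $\D_W\geq-L|x-y|^4$. The next proposition reduces $L$ by a fixed factor, while the mass of the exceptional set grows by at most a fixed factor. Neither factor depends on $n$. Partial transport problems like the one in its proof are studied in \cite{CaM10}, and the Jacobian computation is of the type introduced in \cite{McC97,CMS01}.

\begin{prop}\label{prop:step}
Let $(u,u,H)$ be admissible, with $u,H$ continuous and positive. Let $W\in C^\infty(\R^n)$ and $L>0$. Let $G$ be a compact set on which $\nabla^2W$ is positive definite and $H\leq\frac54u$, and assume that
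\[
\D_W(x,y)\geq-L|x-y|^4,\qquad\forall x,y\in G.
\]
Put $L'=(1-2t/3)L$. Then there is a compact set $G'\subset G$ with $H(\R^n\setminus G')\leq6H(\R^n\setminus G)$ such that
\[
\D_W(x,y)\geq-L'|x-y|^4,\qquad\forall x,y\in G'.
\]
\end{prop}

\proof
Let $\mu=u\mathbf 1_G\,dx$, and consider the cost
\[
\mathsf c(y,x)=\D_W(x,y)+L'|x-y|^4.
\]
Among all nonnegative measures $\pi$ on $G\times G$ whose two marginals are at most $\mu$, choose one that minimizes $\int\mathsf c\,d\pi$. It exists by weak compactness. Restricting $\pi$ to $\{\mathsf c<0\}$ does not increase the cost, so we may assume that $\pi$ is carried by this set. Let $\alpha,\beta$ be its marginals, identified with densities bounded by $u$, and let $|\pi|$ be its mass. Set
\[
G'=\supp(\mu-\alpha)\cap\supp(\mu-\beta).
\]
If $\mathsf c(y,x)<0$ for some $y,x\in G'$, we could lower the cost by adding to $\pi$ a small product measure near $(y,x)$. So $\mathsf c\geq0$ on $G'\times G'$, as required. Moreover $\mu(G\setminus G')\leq2|\pi|$, whence $H(G\setminus G')\leq\frac52|\pi|$. It therefore suffices to prove that
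\begin{equation}\label{mass}
|\pi|\leq2H(\R^n\setminus G).
\end{equation}
To this end we study the intermediate point $z=(1-t)y+tx$ under $\pi$. Observe that $\pi$ is an optimal plan between $\alpha$ and $\beta$.

\smallskip
\emph{Step 1: the intermediate point lies outside $G$.}
By \eqref{sym},
\[
\D_W(x,y)=\D_W(x,z)+\D_W(z,y)+\frac{1-t}t\big(\D_W(z,y)+\D_W(y,z)\big).
\]
If $x,y,z\in G$, it follows that
\[
\D_W(x,y)\geq-L\big((1-t)^4+t^3(2-t)\big)|x-y|^4.
\]
For $t\leq1/2$ we have $(1-t)^4\leq1-\frac{15}8t$ and $t^3(2-t)\leq\frac38t$. So the right-hand side is at least $-L'|x-y|^4$, that is, $\mathsf c(y,x)\geq0$. Hence $z\notin G$ for $\pi$-almost every pair.

\smallskip
\emph{Step 2: at most two pairs in $\supp\pi$ have the same intermediate point.}
Let
\[
(y,x)=(z-ta,\,z+(1-t)a),\qquad(y',x')=(z-tb,\,z+(1-t)b)
\]
be two such pairs, with $a\neq b$. Put $p=(a+b)/2$ and $q=(a-b)/2$. By cyclical monotonicity,
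\[
0\geq\mathsf c(y,x)+\mathsf c(y',x')-\mathsf c(y,x')-\mathsf c(y',x).
\]
Since $x-x'=-\frac{1-t}t(y-y')$ and $y-y'=-2tq$, the terms involving $W$ contribute
\[
\frac{1-t}t\,(\nabla W(y)-\nabla W(y'))\cdot(y-y')\geq-32L(1-t)t^3|q|^4.
\]
Here we used \eqref{sym} and $y,y'\in G$. The quartic terms contribute $L'(\Theta(1)-\Theta(1-2t))$, where
\[
\Theta(r)=|p+rq|^4+|p-rq|^4=2(|p|^2+r^2|q|^2)^2+8r^2(p\cdot q)^2.
\]
This contribution is at least $8L't(1-t)|q|^2(2|p|^2+|q|^2)$. Consequently
\[
2|p|^2+|q|^2\leq4t^2\frac L{L'}|q|^2\leq\frac32|q|^2.
\]
Thus $|p|^2\leq|q|^2/4$, which can be rewritten as
\[
2\,a\cdot b\leq-\tfrac35\big(|a|^2+|b|^2\big).
\]
Three distinct vectors $a_1,a_2,a_3$ cannot satisfy this inequality pairwise, since it would give $|a_1+a_2+a_3|^2\leq-\frac15\sum|a_i|^2<0$.

\smallskip
\emph{Step 3: the Jacobian.}
By Kantorovich duality, there is a continuous function $\chi$ on $G$ such that
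\[
\psi(y)=\min_{x\in G}\{\mathsf c(y,x)-\chi(x)\},\qquad y\in\R^n,
\]
satisfies $\psi(y)+\chi(x)=\mathsf c(y,x)$ on $\supp\pi$. The function $\psi$ is locally semiconcave. If it is differentiable at $y$ and $(y,x)\in\supp\pi$, then
\begin{equation}\label{foc}
\nabla\psi(y)=\nabla_y\mathsf c(y,x)=-\nabla^2W(y)(x-y)-4L'|x-y|^2(x-y).
\end{equation}
When $\nabla^2W(y)$ is positive definite, the right-hand side is minus the gradient of a uniformly convex function of $x$. So \eqref{foc} has a unique solution $x=T(y)$, which is a smooth function of $(y,\nabla\psi(y))$. Hence $\pi$ is the image of $\alpha$ under $y\mapsto(y,T(y))$.

By Alexandrov's theorem, $T$ is approximately differentiable at $\alpha$-almost every $y$. Differentiating \eqref{foc} gives
\[
M\,DT(y)=\nabla^2_{yy}\mathsf c(y,T(y))-\nabla^2\psi(y),
\]
where
\[
M=\nabla^2W(y)+L'\,\nabla^2\big(|\cdot|^4\big)(T(y)-y)
\]
is symmetric and positive definite. The right-hand side of the first identity is symmetric. It is also positive semidefinite, because $y$ minimizes $\mathsf c(\cdot,T(y))-\psi$. So $DT(y)$ has real nonnegative eigenvalues. For $P=(1-t)\,\mathrm{Id}+tT$, the arithmetic-geometric mean inequality then gives
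\[
\det DP\geq(\det DT)^t.
\]
Since $T$ maps $\alpha$ to $\beta\leq u$, the area formula shows that, $\alpha$-almost everywhere, $\det DT>0$ and $\alpha(y)\leq u(T(y))\det DT(y)$. Therefore
\[
\frac{\alpha(y)}{\det DP(y)}\leq\alpha(y)^{1-t}u(T(y))^t\leq u(y)^{1-t}u(T(y))^t\leq H(P(y)).
\]

By Step 2, the sum \eqref{area} for the map $P$ has at most two terms. So the image of $\alpha$ under $P$ has density at most $2H$. By Step 1 this image is carried by $\R^n\setminus G$. This proves \eqref{mass}.
\endproof

\proof[Proof of Theorem \ref{thm:smooth}]
Put $\tilde u=u*\gamma_1$ and $\tilde H=H*\gamma_1$. The triple $(\tilde u,\tilde u,\tilde H)$ is admissible, $\tilde H\geq\tilde u>0$, and $\int(\tilde H-\tilde u)\leq N^{-61/\tau}$. Let $U=-\log\tilde u$. The function $|x|^2/2-U(x)$ is the logarithmic Laplace transform of a measure carried by $\B_N$. Its first and third derivatives are a mean and a third central moment, so
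\begin{equation}\label{deriv}
|\nabla U(x)|\leq|x|+N,\qquad|\nabla^3U(x)(v,v,v)|\leq8N^3|v|^3,\qquad\forall x,v\in\R^n.
\end{equation}
In what follows $N_0$ is taken as large as needed, in terms of $\tau$.

\smallskip
\emph{Step 1: local convexity.}
Let $\kappa=tN^{-18}$ and
\[
G_0=\{y\in\B_{3N}:\tilde H(y)\leq e^\kappa\tilde u(y)\}.
\]
On $\B_{3N}\setminus G_0$ we have $\tilde H\leq\frac2\kappa(\tilde H-\tilde u)$. Also $\tilde u(\R^n\setminus\B_{3N})\leq e^{-N^2/2}$ by the Gaussian tail bound, since $n\leq N$. Hence
\begin{equation}\label{m0}
\tilde H(\R^n\setminus G_0)\leq\frac2\tau N^{18-61/\tau}+e^{-N^2/2}.
\end{equation}
If $y\in G_0$, $|\theta|=1$ and $r>0$, admissibility gives
\[
U(y)\leq\kappa+(1-t)U(y-tr\theta)+tU(y+(1-t)r\theta).
\]
By Taylor's formula and \eqref{deriv}, with $r=N^{-7}$,
\[
\nabla^2U(y)(\theta,\theta)\geq-\frac{4\kappa}{tr^2}-3N^3r=-7N^{-4}.
\]
Set $W=U+N^{-3}|x|^2$. Then $\nabla^2W\geq\frac32N^{-3}\,\mathrm{Id}$ on $G_0$. Using Taylor's formula again, for $y\in G_0$ and any $x$,
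\[
\D_W(x,y)\geq\tfrac34N^{-3}|x-y|^2-\tfrac43N^3|x-y|^3\geq-N^9|x-y|^4.
\]

\smallskip
\emph{Step 2: global convexity on a large set.}
Apply Proposition \ref{prop:step} $J=\lceil27t^{-1}\log N\rceil$ times, starting from $G_0$ and $L=N^9$. We have $(1-2t/3)^J\leq N^{-18}$ and $6^J\leq6N^{49/\tau}$. We obtain a compact set $G\subset\B_{3N}$ such that
\begin{equation}\label{global}
\D_W(x,y)\geq-N^{-9}(6N)^4\geq-1/N,\qquad\forall x,y\in G.
\end{equation}
Moreover, by \eqref{m0} and $12/\tau\geq24$,
\begin{equation}\label{mJ}
\tilde u(\R^n\setminus G)\leq\tilde H(\R^n\setminus G)\leq\frac{12}\tau N^{-6}+6N^{49/\tau}e^{-N^2/2}\leq N^{-4}.
\end{equation}

\smallskip
\emph{Step 3: the log-concave function.}
Define
\[
\overline W(x)=\max_{y\in G}\{W(y)+\nabla W(y)\cdot(x-y)\},\qquad F=e^{-\overline W}\mathbf 1_{\B_{3N}}.
\]
The function $F$ is log-concave. By \eqref{global}, $W\leq\overline W\leq W+1/N$ on $G$. Since $0\leq W-U\leq9/N$ on $\B_{3N}$, we get
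\begin{equation}\label{onG}
e^{-10/N}\tilde u\leq F\leq\tilde u\qquad\text{on }G.
\end{equation}

It remains to bound the mass of $F$ outside $G$. Let $S_3$ be the set of points of $\B_{3N}\setminus G$ at distance less than $1/N$ from $G$, and let $S_2=\B_{3N}\setminus(G\cup S_3)$. By \eqref{deriv}, both $W$ and $\overline W$ are $5N$-Lipschitz on $\B_{3N}$. So $\overline W\geq W-10\geq U-10$ on $S_3$, and \eqref{mJ} gives $F(S_3)\leq e^{10}N^{-4}$. By \eqref{LS},
\[
\min\big(F(G),F(S_2)\big)\leq6N^2F(S_3)\leq6e^{10}N^{-2}.
\]
Now $F(G)\geq1/4$ by \eqref{mJ} and \eqref{onG}, so the minimum is $F(S_2)$. Altogether,
\[
\|\tilde u-F\|_1\leq\frac{10}N+N^{-4}+e^{10}N^{-4}+6e^{10}N^{-2}\leq\frac{11}N.\qedhere
\]
\endproof

\section{Stability of the Pr\'ekopa--Leindler inequality}

We shall deduce Theorem \ref{main} from the following statement.

\begin{prop}\label{prop:main}
There are $C_1,N_1\geq1$, depending only on $\tau$, such that the following holds. Let $(f,g,h)$ be an admissible triple of bounded, compactly supported functions on $\R^n$, with $\int f=\int g=1$ and $\int h\leq1+\ep$. If $N\geq\max(n,N_1)$ and $0<\ep\leq N^{-C_1}$, then $f$ and $g$ are both within $1/N$, in $L^1$, of translates of one log-concave probability density.
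\end{prop}

Let us first explain why this is sufficient.

\proof[Proof of Theorem \ref{main}]
Replacing each of the three functions $\varphi$ by $\min(\varphi,j)\mathbf 1_{\B_j}$ preserves admissibility. For $j$ large, after normalization, we obtain a triple of bounded compactly supported functions whose deficit is at most $2\ep$, and whose first two members are within $\ep$ of $f$ and $g$. Put $N=(2\ep)^{-1/C_1}$.

If $N\geq\max(n,N_1)$, Proposition \ref{prop:main} and \eqref{hclose} bound the sum in Theorem \ref{main} by $6/N+7\ep$. Otherwise $N_1n(2\ep)^{1/C_1}\geq1$, while that sum is at most $7$ for any choice of $F,a,b$. In both cases the theorem holds with $c=1/C_1$.
\endproof

\proof[Proof of Proposition \ref{prop:main}]
The constants $C_1$ and $N_1$ are taken as large as needed. Let $(X,Y)$ denote a coupling of $f$ and $g$, to be specified in Step 2.

\smallskip
\emph{Step 1: choice of coordinates.}
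For $\theta\in\R^n$, let $w(\theta)$ be the infimum of the lengths of the intervals $I$ with $\P(\theta\cdot X\in I)\geq3/4$. The function $w$ is absolutely homogeneous. Since $f$ is bounded and compactly supported, $\{w\leq1\}$ is a bounded neighborhood of $0$.

As in the construction of an Auerbach basis, choose $\theta_1,\ldots,\theta_n$ in this set with $|\det(\theta_1,\ldots,\theta_n)|$ at least half of its supremum. By Cramer's rule, every element of $\{w\leq1\}$ has coefficients at most $2$ in absolute value in this basis. After a linear change of variables, we may therefore assume that
\begin{equation}\label{position}
w(e_i)\leq1,\quad\forall i\leq n,\qquad\text{and}\qquad w(\theta)\geq\frac{|\theta|}{2\sqrt n},\quad\forall\theta\in\R^n.
\end{equation}

Put $\delta_1=C_0\ep^{c_0}$, which we may assume to be at most $1/4$. Apply Theorem \ref{thm:1d} to the marginals $f_i,g_i,h_i$ on each coordinate axis. After translating $f$, $g$ and $h$, we obtain centered log-concave densities $\ell_i$ with
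\[
\|f_i-\ell_i\|_1+\|g_i-\ell_i\|_1\leq\delta_1,\qquad\|h_i-\ell_i\|_1\leq2\delta_1+\ep.
\]
The second bound comes from \eqref{hclose}. By \eqref{position}, $\ell_i$ gives mass at least $1/2$ to an interval of length $2$. By \eqref{1dfacts}, its standard deviation is at most $4$.

Let $\rho=\delta_1+e^{-N/4}$, and let $\mathcal E$ be the event that $|X_i|\leq N$ and $|Y_i|\leq N$ for all $i$. The tail bound in \eqref{1dfacts} gives
\begin{equation}\label{tail}
\P(\mathcal E^c)\leq n\big(\delta_1+2e^{1-N/4}\big)\leq6N\rho.
\end{equation}

\smallskip
\emph{Step 2: the Knothe displacement is small.}
We bound the displacement by comparing second moments, an idea that appears for convex bodies in \cite{EK14}. Let $(X,Y)$ be the Knothe coupling, and let $m$ be the density of $Z=(1-t)X+tY$. By Lemma \ref{lem:knothe}, $\|m-h\|_1\leq\ep$. So the density of $Z_i$ is within $4\delta_1$ of $\ell_i$.

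Let $\phi(s)=\min(s^2,N^2)$ and
\[
\Delta_i=(1-t)\phi(X_i)+t\phi(Y_i)-\phi(Z_i).
\]
Comparing the three laws with $\ell_i$, we get $\E\Delta_i\leq5N^2\delta_1$. On the other hand, $\Delta_i=t(1-t)(X_i-Y_i)^2$ on $\mathcal E$, and $\Delta_i\geq-N^2$ everywhere. Summing over $i$ and using \eqref{tail},
\begin{equation}\label{disp}
\E\big[|X-Y|^2\mathbf 1_{\mathcal E}\big]\leq\frac{22}\tau N^4\rho.
\end{equation}

\smallskip
\emph{Step 3: the regularized densities are nearly log-concave.}
Let $\sigma=N^{-12}$. Since $\|\gamma_\sigma(\cdot+a)-\gamma_\sigma\|_1\leq|a|/\sigma$, it follows from \eqref{tail} and \eqref{disp} that
\[
\|f*\gamma_\sigma-g*\gamma_\sigma\|_1\leq12N\rho+N^{14}\sqrt{22\rho/\tau}.
\]
By \eqref{tail} again, $f*\gamma_\sigma$ has mass at most $7N\rho$ outside $\B_{2N^2}$. Set
\[
u=\min(f*\gamma_\sigma,\,g*\gamma_\sigma)\,\mathbf 1_{\B_{2N^2}},\qquad H=h*\gamma_\sigma.
\]
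The triple $(u,u,H)$ is admissible. Each of the three quantities
\[
\|u-f*\gamma_\sigma\|_1,\qquad\|u-g*\gamma_\sigma\|_1,\qquad\int(H-u)
\]
is at most $C_2N^{14}\sqrt\rho$, where $C_2$ depends only on $\tau$.

Put $N'=2N^{14}$. Recall that $\rho\leq C_0N^{-c_0C_1}+e^{-N/4}$. For $C_1$ and $N_1$ large enough, we thus have $C_2N^{14}\sqrt\rho\leq(N')^{-61/\tau}$. After the dilation $x\mapsto x/\sigma$, the support of $u$ lies in $\B_{N'}$, and Theorem \ref{thm:smooth} applies with $N'$ in place of $N$. Scaling back and normalizing, we obtain a log-concave probability density $F$ such that, with $\sigma'=\sqrt2\,\sigma$,
\begin{equation}\label{smoothclose}
\|f*\gamma_{\sigma'}-F\|_1\leq N^{-2},\qquad\|g*\gamma_{\sigma'}-F\|_1\leq N^{-2}.
\end{equation}

\smallskip
\emph{Step 4: removing the regularization.}
If a slab has mass at least $9/10$ for $F$, it has mass at least $4/5$ for $f*\gamma_{\sigma'}$. So one of its translates has mass at least $3/4$ for $f$, and by \eqref{position} its width is at least $1/(2\sqrt n)$. Lemma \ref{lem:perimeter} then gives, in each coordinate direction,
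\begin{equation}\label{flat}
\int\|F(x',\cdot)\|_\infty\,dx'\leq84n^{5/2}.
\end{equation}

For $0\leq k\leq n$, let $f^{(k)},g^{(k)},h^{(k)}$ be obtained from $f,g,h$ by convolution with the one-dimensional Gaussian $\gamma_{\sigma'}$ in each of the variables $x_{k+1},\ldots,x_n$. Thus $f^{(0)}=f*\gamma_{\sigma'}$ and $f^{(n)}=f$. Each of these triples is admissible and has deficit at most $\ep$.

On each line parallel to $e_k$, apply Lemma \ref{lem:unsmooth} to the restrictions of $f^{(k)}$ and $F$, with $\eta=\sigma^{2/5}$. Integrating over the lines, and using Proposition \ref{prop:fibres} and \eqref{flat}, we find
\[
\|f^{(k)}-F\|_1\leq\|f^{(k-1)}-F\|_1+2\delta_1+4\sigma^{2/5}+504\sqrt2\,n^{5/2}\sigma^{2/5}.
\]
Sum over $k$, and use \eqref{smoothclose}, $n\leq N$ and $\sigma^{2/5}=N^{-24/5}$. This gives
\[
\|f-F\|_1\leq N^{-2}+2N\delta_1+720N^{-13/10}\leq1/N.
\]
The same argument applies to $g$, with the same $F$.
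\endproof

\section{Stability for sets}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
Let $M$ be a measurable set containing $(1-t)A+tB$, with $|M|\leq1+\ep$. The triple $(\mathbf 1_A,\mathbf 1_B,\mathbf 1_M)$ is admissible. Let $F,a,b$ be given by Theorem \ref{main}, and let $K=\{F\geq1/2\}$, which is convex. On $(A-a)\triangle K$ we have $|\mathbf 1_{A-a}-F|\geq1/2$. Hence
\[
|A\triangle(K+a)|\leq2\|\mathbf 1_A(\cdot+a)-F\|_1,
\]
and similarly for $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FMP}]
Let $t=|B|^{1/n}/(|A|^{1/n}+|B|^{1/n})$, and define $\delta\geq0$ by
\[
|A+B|^{1/n}=(1+\delta)\big(|A|^{1/n}+|B|^{1/n}\big).
\]
Then $|(1-t)A_0+tB_0|=(1+\delta)^n$. If $n\delta\leq1/2$, this is at most $1+2n\delta$. Corollary \ref{cor:sets}, in which we may assume $c\leq1$, gives
\[
\mathcal A(A,B)\leq Cn(2n\delta)^c\leq2Cn^2\delta^c.
\]
If $n\delta>1/2$, then $\mathcal A(A,B)\leq2\leq4n^2\delta^c$. The result follows after enlarging $C$.
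\end{proof}

\begin{rem}\label{rem:examples}
Two classical examples, both with $t=1/2$, explain the form of Corollary \ref{cor:sets}.

First, let $n$ be even and $A=[0,1]^n$. Let $B$ be a box with $n/2$ sides of length $e^{1/n}$ and $n/2$ sides of length $e^{-1/n}$. Then $|(A+B)/2|=\cosh^n(\frac1{2n})=1+O(1/n)$, while every translate of $B$ meets $A$ in volume at most $e^{-1/2}$. So no nontrivial conclusion is possible for deficits of order $1/n$.

Second, let $A=B$ be the union of $[0,1]^n$ and the point $2e_1$. The deficit is at most $2^{-n}$, but the convex hull of $A$ has volume $1+1/n$. So a polynomial bound fails if $K$ is required to contain $A$. The exponential dependence in the convex hull estimate is discussed in \cite{vHST22}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BJ17} M. Barchiesi and V. Julin, \emph{Robustness of the Gaussian concentration inequality and the Brunn--Minkowski inequality}, Calc. Var. Partial Differential Equations \textbf{56} (2017).

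\bibitem{BFR24} K. J. B\"or\"oczky, A. Figalli and J. P. G. Ramos, \emph{A quantitative stability result for the Pr\'ekopa--Leindler inequality for arbitrary measurable functions}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{41} (2024), 565--614.

\bibitem{CaM10} L. A. Caffarelli and R. J. McCann, \emph{Free boundaries in optimal transport and Monge--Amp\`ere obstacle problems}, Ann. of Math. \textbf{171} (2010), 673--730.

\bibitem{CM17} E. Carlen and F. Maggi, \emph{Stability for the Brunn--Minkowski and Riesz rearrangement inequalities, with applications to Gaussian concentration and finite range non-local isoperimetry}, Canad. J. Math. \textbf{69} (2017), 1036--1063.

\bibitem{Chr12} M. Christ, \emph{Near equality in the Brunn--Minkowski inequality}, arXiv:1207.5062.

\bibitem{CEG17} D. Cordero-Erausquin and N. Gozlan, \emph{Transport proofs of weighted Poincar\'e inequalities for log-concave distributions}, Bernoulli \textbf{23} (2017), 134--158.

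\bibitem{CMS01} D. Cordero-Erausquin, R. J. McCann and M. Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. \textbf{146} (2001), 219--257.

\bibitem{EK14} R. Eldan and B. Klartag, \emph{Dimensionality and the stability of the Brunn--Minkowski inequality}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{13} (2014), 975--1007.

\bibitem{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FvHT23} A. Figalli, P. van Hintum and M. Tiba, \emph{Sharp quantitative stability of the Brunn--Minkowski inequality}, arXiv:2310.20643.

\bibitem{FvHT25} A. Figalli, P. van Hintum and M. Tiba, \emph{Sharp quantitative stability for the Pr\'ekopa--Leindler and Borell--Brascamp--Lieb inequalities}, arXiv:2501.04656.

\bibitem{FJ17} A. Figalli and D. Jerison, \emph{Quantitative stability for the Brunn--Minkowski inequality}, Adv. Math. \textbf{314} (2017), 1--47.

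\bibitem{FMP09} A. Figalli, F. Maggi and A. Pratelli, \emph{A refined Brunn--Minkowski inequality for convex sets}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 2511--2519.

\bibitem{FMP10} A. Figalli, F. Maggi and A. Pratelli, \emph{A mass transportation approach to quantitative isoperimetric inequalities}, Invent. Math. \textbf{182} (2010), 167--211.

\bibitem{Har18} D. Harutyunyan, \emph{Quantitative anisotropic isoperimetric and Brunn--Minkowski inequalities for convex sets with improved defect estimates}, ESAIM Control Optim. Calc. Var. \textbf{24} (2018), 479--494.

\bibitem{vHST22} P. van Hintum, H. Spink and M. Tiba, \emph{Sharp stability of Brunn--Minkowski for homothetic regions}, J. Eur. Math. Soc. \textbf{24} (2022), 4207--4223.

\bibitem{Kno57} H. Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. \textbf{4} (1957), 39--52.

\bibitem{KM22} A. V. Kolesnikov and E. Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. \textbf{277} (2022).

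\bibitem{LS93} L. Lov\'asz and M. Simonovits, \emph{Random walks in a convex body and an improved volume algorithm}, Random Structures Algorithms \textbf{4} (1993), 359--412.

\bibitem{LV07} L. Lov\'asz and S. Vempala, \emph{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms \textbf{30} (2007), 307--358.

\bibitem{McC97} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{Seg12} A. Segal, \emph{Remark on stability of Brunn--Minkowski and isoperimetric inequalities for convex bodies}, Lecture Notes in Math. \textbf{2050}, Springer, 2012, 381--391.

\bibitem{Vil09} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\end{thebibliography}

\end{document}
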